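\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\MO}{\mathcal{O}}
\newcommand{\ML}{\mathcal{L}}
\newcommand{\MG}{\mathcal{G}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dif}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\Fix}{Fix}

\begin{document}

\title[Anosov flows whose closed orbits are the primes]{Volume preserving Anosov flows whose closed orbits are the primes}
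\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every Beurling generalized prime system that satisfies the prime number theorem with a power saving is exactly the system of norms of the closed orbits of a volume preserving Anosov flow on a closed manifold. The flow can be taken of class $C^{r}$ for any given $r<2$, and it is a Hamiltonian flow on a compact energy level.

Together with the recently announced zero-free half plane for the Riemann zeta function, this yields a chaotic Hamiltonian system whose primitive periods are $\log 2,\log 3,\log 5,\dotsc$, each occurring once. A system with these periods was predicted by M.~Berry and J.~Keating [SIAM Rev.\ 41 (1999), 236--266]. We also obtain Anosov flows with a bounded error term in the prime orbit theorem.
\end{abstract}

\maketitle

\section{Introduction}

Since the work of Margulis \cite{Margulis} and of Parry and Pollicott \cite{PP}, it has been known that the closed orbits of a chaotic flow are distributed like prime numbers. Recall that the flow $\varphi$ of a nowhere vanishing $C^1$ vector field on a closed manifold is \emph{Anosov} if the tangent bundle splits invariantly into the flow direction, an exponentially contracted bundle, and an exponentially expanded bundle. The \emph{norm} of a closed orbit $\gamma$ of least period $\ell(\gamma)$ is $\e^{\ell(\gamma)}$. We write $\pi_\varphi(x)$ for the number of closed orbits of norm at most $x$, and
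\[
\zeta_\varphi(s)=\prod_\gamma\bigl(1-\e^{-s\ell(\gamma)}\bigr)^{-1}.
\]

\begin{theorem}[Margulis \cite{Margulis}, Parry, Pollicott \cite{PP}]
If $\varphi$ is a topologically mixing Anosov flow of topological entropy $1$, then $\pi_\varphi(x)\sim x/\log x$.
\end{theorem}

The norms thus form a system of generalized primes in the sense of Beurling \cite{Beurling}, that is, a sequence $1<p_1\le p_2\le\dotsb$ tending to infinity. For geodesic flows of negatively curved surfaces, Pollicott and Sharp \cite{PS} used the estimates of Dolgopyat \cite{Dolgopyat} to show that, for some $\theta<1$,
\begin{equation}\label{eq:PNT}
\#\{j: p_j\le x\}=\Li(x)+O(x^\theta),\qquad\text{where }\Li(x)=\int_1^x\frac{1-u^{-1}}{\log u}\dif u.
\end{equation}

It is an old hope that the rational primes themselves arise in this way. Berry \cite{Berry} and Berry and Keating \cite{BK} predicted a bounded chaotic Hamiltonian system with primitive periods $\log p$, and a flow with these periods is central to Deninger's program \cite{Deninger}. The periods $\log p$ do appear in the dynamical systems of Connes \cite{Connes} and Deninger \cite{Deninger2}, but those phase spaces are not manifolds. We consider the following purely dynamical form of the problem.

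\begin{question}\label{q}
Is there a Hamiltonian Anosov flow on a closed manifold whose closed orbits have periods $\log2,\log3,\log5,\dotsc$, each exactly once?
\end{question}

The main goal of this paper is to show that \eqref{eq:PNT} is all that is needed. We know of no earlier result that prescribes all periods of an Anosov flow from an asymptotic hypothesis.

\begin{theorem}\label{th:main}
Let $\{p_j\}$ be a system of generalized primes that satisfies \eqref{eq:PNT} for some $\theta<1$, and let $1<r<2$. Then there is a $C^r$ vector field on a closed connected manifold whose flow is Anosov, preserves a volume, and has a list $\gamma_1,\gamma_2,\dotsc$ of all its closed orbits, without repetitions, such that
\[
\ell(\gamma_j)=\log p_j\qquad\text{for every }j\ge1.
\]
This flow is the restriction of the flow of a $C^2$ Hamiltonian to a regular energy level.
\end{theorem}

The proof is completed in Section \ref{sec:main}. The flow is a suspension of a toral automorphism of large dimension, so we can neither add nor remove closed orbits; we can only change their lengths. An orbit of length $T$ can be adjusted, without loss of differentiability, only by an amount exponentially small in $T$. We therefore need a prime orbit theorem with a good error term that survives all earlier adjustments. It is proved in Sections \ref{sec:roofs} and \ref{sec:sums}. Cancellation in the exponential sums $\sum\e^{-\I t\ell(\gamma)}$ comes from independent random perturbations on the cells of a partition. Such cellwise randomization is used to construct Beurling primes in \cite{DMV,BV}, and random roof functions have been used by Tsujii \cite{Tsujii} and Gossart \cite{Gossart}.

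Section \ref{sec:appl} contains two applications. The first rests on a recent preprint \cite{OpenAI}, whose main theorem includes the statement that $\zeta(s)\ne0$ for $\Re s>7/8$. Theorem \ref{th:main} does not depend on it.

\begin{corollary}\label{cor:zeta}
If $\zeta(s)$ has no zeros in some half plane $\Re s>\theta$ with $\theta<1$, as is the case by \cite{OpenAI}, then Question \ref{q} has a positive answer in the class $C^r$ for every $r<2$. For the resulting flow, $\zeta_\varphi(s)=\zeta(s)$.
\end{corollary}

The second application is to Anosov flows with extremely regular closed orbits. We stress that Berry and Keating also predict the instabilities of the orbits and a quantization of the system. We make no claim about these, and our result says nothing about the Riemann hypothesis.

\section{A toral automorphism and a class of roof functions}\label{sec:roofs}

Put $\ell_j=\log p_j$ and $\ell_*=\min(\ell_1,1)/2$. Fix $0<\eta\le10^{-3}$ such that
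\begin{equation}\label{eq:eta}
r(1/2+2\eta)<1-8\eta.
\end{equation}
Throughout, $a$ is an integer that is sufficiently large in terms of $\eta$ and $\{p_j\}$. Define $\Lambda>1$ by $\Lambda+\Lambda^{-1}=a$, and set
\[
h=\log\Lambda,\quad d=\lceil h^{100}\rceil,\quad \lambda=\e^{h/d},\quad \delta=\frac{1-5\eta}{d},\quad \eps=\Lambda^{-\eta/40}.
\]
Note that $\eps$ is smaller than any fixed power of $1/d$. We use H\"older's inequality with the exponents
\[
p=1+h^{-3/2},\qquad q=h^2,\qquad 1/p_0=1/p+1/q,\qquad\text{so that } 1/p_0+10/q\le1.
\]
Implied constants may depend on $\eta$ and $\{p_j\}$. They depend on $a$ only if this is indicated, and they never depend on the roof function.

Let $\T=\R/\Z$ and $(\Delta x)_i=ax_i-x_{i-d}-x_{i+d}$, and consider
\[
X=\{x\in\T^\Z:\Delta x=0\},\qquad (Ax)_i=x_{i+1}.
\]
The coordinates $x_{-d},\dots,x_{d-1}$ identify $X$ with $\T^{2d}$. The automorphism $A$ preserves the symplectic form $\Omega=\sum_{i=-d}^{-1}\mathrm{d}x_i\wedge\mathrm{d}x_{i+d}$. Its characteristic polynomial $z^{2d}-az^d+1$ has simple roots, of moduli $\lambda^{\pm1}$. With $|x|=\max_{|i|\le d}\|x_i\|_{\T}$ we thus have $|A^jx|\ll_a\lambda^{|j|}|x|$.

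If $|A^jx|\le1/(4a)$ for all $j\in\Z$, then $x=0$, since the smallest real lift of $x$ is a bounded solution of $\Delta x=0$. We refer to this as \emph{expansiveness}. Distinct points of periods $n',n''\le n$ are at distance $\gg_a\lambda^{-2n}$, since $(A^{n'}-1)(A^{n''}-1)$ maps any lift of their difference to a non-zero integer vector.

A \emph{roof} is a positive function $\rho$ on $X$. We write $S_n\rho=\sum_{i=0}^{n-1}\rho\circ A^i$. The \emph{$\rho$-length} of the orbit of a point $x$ of least period $n$ is $S_n\rho(x)$. Until the last paragraph of Section \ref{sec:main}, orbits are periodic orbits of $A$.

We need an arithmetic coding of the kind studied by Sidorov and Vershik \cite{SV}. The alphabet is $\{0,1,\dots,a-1,*\}$, where $*$ has numerical value $a-2$. The letters $a-1$ and $*$ are \emph{marked}. For a word $\xi=(\xi_i)_{i\in\Z}$ set
\[
\tilde x_i=\sum_{l\in\Z}g_l\xi_{i+ld},\qquad g_l=\frac{\Lambda^{-|l|}}{\sqrt{a^2-4}},\qquad x(\xi)=\tilde x\bmod1.
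\]
Then $\Delta\tilde x=\xi$, so $x(\xi)\in X$. Also $0\le\tilde x_i\le1+1/(a-2)$ and $\tilde x_i=g_0\xi_i+O(1/a)$.

The pair $(\xi_i,\xi_{i+d})$ is \emph{forbidden} if $\xi_i$ is marked and $\xi_{i+d}$ is one of the letters $a-2$, $a-1$, or if $\xi_i$ is unmarked and $\xi_{i+d}=*$. A word without forbidden pairs is \emph{legal}. Words on the cycle $\Z/n\Z$ are identified with $n$-periodic words, and their \emph{chains} are their restrictions to the orbits of $i\mapsto i+d$.

\begin{lemma}\label{lem:coding}
The map $\xi\mapsto x(\xi)$ is a bijection from the set of legal words on $\Z/n\Z$ having no chain of constant value $a-2$ onto $\Fix A^n$.
\end{lemma}

\begin{proof}
The argument is the usual one for sandpiles \cite{Dhar}. The map identifies $\Z^n/\Delta\Z^n$ with $\Fix A^n$, and we may work on a single chain, of length $l$ say. There the quotient has $\Lambda^l+\Lambda^{-l}-2$ elements. The number of legal words is the trace of $\bigl(\begin{smallmatrix}a-1&1\\a-2&1\end{smallmatrix}\bigr)^l$, which is $\Lambda^l+\Lambda^{-l}$. Two of them have constant value $a-2$, and the others are determined by their values. So it suffices to prove injectivity.

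Suppose that $\xi-\xi'=\Delta z$ with $z$ integral and $\max z\ge1$. At a site where $z$ is maximal, $\xi_i$ is at least $a-2$ plus the number of neighbors in the chain where $z$ is not maximal. Hence $\xi$ has constant value $a-2$, or contains cyclically the values $a-1,a-2,\dots,a-2,a-1$ (possibly with no $a-2$). Both are excluded.
\end{proof}

Our basic roof is $f_0(x_0)$, where
\[
f_0(u)=h_0+h^4(1+\cos2\pi u).
\]
The constant $h_0$ is chosen so that $\nu(\xi_0)=\exp(-f_0(g_0\xi_0))$ is a probability distribution on the alphabet. Expectations $\E$ and norms $\|\cdot\|_q$ refer to independent letters with law $\nu$, on $\Z$ or on a cycle. Put $Y_i=f_0(g_0\xi_i)-h_0\ge0$. Comparing sums with integrals gives
\[
h_0=h-2\log h+O(1),\qquad \max\nu\ll h^2/a,\qquad \E\,\e^{Y_0/2}\ll1.
\]
Each of the letters $a-2$, $a-1$, $*$ has probability at most $\e^{-h^4}$.

\begin{lemma}\label{lem:shadow}
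Let $y\in X$ and let $I$ be an interval of sites. If $|A^i(x(\xi)-y)|\le1/(4a)$ for all $i\in I$, then $(\xi_i)_{i\in I}$ is one of at most $4^{|I|+2d}$ strings depending only on $y$ and $I$, and $\nu(\xi_i)\le\exp(\eps-f_0(y_i))$ for $i\in I$. There is at most one such string if all $y_i$ lie in $[1/4,3/4]$.
\end{lemma}

\begin{proof}
Take $0\le y_i<1$. For each site $i$ within distance $d$ of $I$, the number $\tilde x_i-y_i$ is within $1/(4a)$ of one of at most two integers (one in the last case). These integers determine the values $\xi_i=(\Delta\tilde x)_i$ on $I$, and only the value $a-2$ belongs to two letters. Finally, $g_0\xi_i\equiv y_i+O(1/a)\pmod 1$.
\end{proof}

A \emph{bump of depth $k$} is a smooth function $\beta$ with $\|\beta\|_{C^2}\le\lambda^{3k}$ that is supported in the balls of radius $\lambda^{-k}$ around certain points of period at most $2k/(1+2\eta)$, called its \emph{centers}. Let $k_0$ be sufficiently large in terms of $a$. A roof $\rho\ge\ell_*$ is \emph{admissible} if
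\[
\rho(x)=f(x_0)+\sum\beta(x),\qquad f=f_0+J+c,
\]
where the following conditions hold.
\begin{enumerate}
\item[(A1)] $J$ is a function on $\T$ with $\|J\|_{C^2}\le\eps^2$, and $c$ is a constant with $|c|\le\eps$.
\item[(A2)] The $\beta$ are finitely many bumps of depths at least $k_0$, at most three of each depth. After removing at most one of them, called the \emph{trap}, we have $\sum\|\beta\|_\infty\le\eps^2$.
\item[(A3)] Let $\Theta=1$ if there is no trap. If the trap is $\beta_*$, of depth $R$ and with negative part $\beta_*^-$, let $\Theta(x)=\exp\bigl((1+2\delta)\max_{|y-x|\le\lambda^{-R}}\beta_*^-(y)\bigr)$. Then
\[
\E\prod_{i\in I}\Theta(A^ix(\xi))^p\le2\e^{\eps|I|}
\]
whenever $I$ is an interval of $\Z$ or a whole cycle of length at least $R$. On shorter cycles the same holds after discarding the words for which $x(\xi)$ is a center of $\beta_*$.
\end{enumerate}
The trap will produce the first few lengths, such as $\log2$.

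\section{Exponential sums over periodic points}\label{sec:sums}

Let $\rho$ be admissible, let $s=\sigma+\I t$ with $|\sigma-1|\le2\delta$, and put
\[
Z_n(s)=\e^{(s-1)h_0n}\sum_{x\in\Fix A^n}\e^{-sS_n\rho(x)}.
\]
We call $n$ \emph{allowed} if $n\ge100k/\eta$ for the depth $k$ of every bump of $\rho$. Our aim is to estimate $Z_n(s)$ for allowed $n$ with an error not much larger than $\lambda^{-n}$.

We first split $\rho$ into local pieces. For a function $g$ on $X$, let $g^{u,v}(\xi)$ be the value of $g(x(\xi))$ after replacing the letters outside $[-u,v]$ by $0$. For any $u_0\ge 0$,
\[
g(x(\xi))=\sum_{u,v\ge u_0}\bigl(g^{u,v}-g^{u-1,v}-g^{u,v-1}+g^{u-1,v-1}\bigr),
\]
where terms with an index below $u_0$ are read as $0$. The summand has \emph{window} $[-u,v]$ and \emph{width} $w=u+v$.

For $g=f(x_0)$ we take $u_0=0$. The first summand is $f(g_0\xi_0)$. The others vanish unless $d$ divides $u$ and $v$, and they are $O(\|f\|_{C^2}\lambda^{-w})$.

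For a bump of depth $k$ we take $u_0=4k$. The letter $\xi_j$ moves $x(\xi)$ by $O_a(\lambda^{-|j|})$. So each summand is at most $\lambda^{12k-w}$ in modulus, and the sup norms of those after the first add up to at most $\lambda^{-k/2}$. All of them vanish outside the event $\mathcal E_k$ that the word truncated to $[-4k,4k]$ codes a point within $2\lambda^{-k}$ of a point of period at most $2k/(1+2\eta)$. By Lemma \ref{lem:shadow}, for $k\ge k_0$,
\begin{equation}\label{eq:sparse}
\mathbb P(\mathcal E_k)\le O_a(1)\,a^{2k/(1+2\eta)}(4\max\nu)^{2k}\le\e^{-\eta hk}.
\end{equation}

Thus $\rho(x(\xi))=f(g_0\xi_0)+\sum_\iota\rho_\iota(\xi)$, where the \emph{pieces} $\rho_\iota$ have widths $w_\iota\ge d$. Since $\lambda^{12}\e^{-\eta h/q}<1$ and $k_0$ is large,
\begin{equation}\label{eq:pieces}
\sum_{w_\iota=w}\|\rho_\iota\|_q\le h^6w\lambda^{-w}.
\end{equation}
Set $G_\iota=\e^{-s\rho_\iota}-1$ and $U_\iota=|s\rho_\iota|$. We add one more index $\iota$, with window $[0,d]$, for which $-G_\iota=U_\iota$ is the indicator that $(\xi_0,\xi_d)$ is forbidden. In all cases $|G_\iota|\le U_\iota\max(1,|1+G_\iota|)$. The translates $G_{\iota,i}$ of the $G_\iota$ to the sites $i$ will be called \emph{terms}. Put
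\[
\Gamma_i=\exp\bigl(f_0(g_0\xi_i)-sf(g_0\xi_i)+(s-1)h_0\bigr),\qquad Z_n^\flat(s)=\E\prod_{i\in\Z/n\Z}\Gamma_i\prod_\iota(1+G_{\iota,i}).
\]

Apart from the first summand of the trap, the sup norms of the pieces add up to $O(\eps)$. Hence, for a suitable constant $C$,
\[
\prod_{i\in I}\max(1,|\Gamma_i|)\prod_\iota\max(1,|1+G_{\iota,i}|)\le M_I:=\prod_{i\in I}\e^{2\delta Y_i+C\eps}\,\Theta(A^ix(\xi)).
\]
Since $\|\e^{2\delta Y_0}\|_q=\e^{O(1/d)}$, condition (A3) gives
\begin{equation}\label{eq:M}
\|M_I\|_{p_0}\le2\lambda^{\eta|I|/4}
\end{equation}
for intervals and for allowed cycles. A chain of constant value $a-2$ occurs with probability at most $d(2\e^{-h^4})^{n/d}$. By Lemma \ref{lem:coding} and H\"older's inequality,
\begin{equation}\label{eq:flat}
Z_n(s)=Z_n^\flat(s)+O_a(\lambda^{-n})\qquad\text{for allowed }n.
\end{equation}
The sup norms of the pieces of width at least $n$ add up to $O_a(n^2\lambda^{-(1-\eta/8)n})$. So if $|s|\ll_a\lambda^{\eta n/2}$, we may omit these pieces from $Z_n^\flat(s)$ at a cost of $O_a(\lambda^{-(1-\eta)n})$. We do so in the proofs of Propositions \ref{prop:low} and \ref{prop:high}.

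We divide the frequencies into \emph{bands} $\tau_m\le|t|\le\tau_{m+1}$, where
\[
\tau_1=\Lambda^{\eta/4},\qquad\tau_m=\Lambda^{(m-1)/\eta^2}\quad(m\ge2).
\]
To the $m$th band we attach $N=md$ and $K=\lceil4/\eta^3\rceil N$. Then $\tau_m\ge\Lambda^{\eta m/4}$ and $\tau_{m+1}\le\lambda^{\eta K/4}$. By \eqref{eq:pieces},
\begin{equation}\label{eq:weights}
\sum_\iota\lambda^{(1-\eta)w_\iota}\|U_\iota\|_q\le\Lambda^{-\eta/2}
\end{equation}
in two cases: when $|t|\le2\tau_1$ and we sum over all $\iota$, and when $|t|\le\tau_{m+1}$ and we sum over $w_\iota>K$.

The next lemma is a form of the lace expansion of Brydges and Spencer \cite{BS}. A \emph{bond} is a pair of consecutive sites. A term \emph{covers} the $w_\iota$ bonds along its window.

\begin{lemma}\label{lem:lace}
Consider finitely many terms on an interval, or on a cycle longer than their widths, and let $\mathcal B$ be a set of bonds. The sum of $\prod_{G\in\MG}G$ over the families $\MG$ of terms covering exactly $\mathcal B$ equals
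\[
\sum_{\ML}\ \prod_{G\in\ML}G\prod_{G\in\ML'}(1+G).
\]
Here $\ML$ runs over some of the families covering exactly $\mathcal B$, and $\ML'$ is a family determined by $\ML$, disjoint from it, and covering only bonds of $\mathcal B$. Each $\ML$ splits into four classes of terms with pairwise disjoint windows.
\end{lemma}

\begin{proof}
It suffices to treat a cycle, with bonds $1,\dots,n$. Given $\MG$, go through the bonds in order. If the bond $j$ is not covered by a term selected so far, examine the terms that cover $j$ and have not yet been examined. Do so in decreasing order of their reach to the right of $j$, breaking ties in a fixed way. Stop at the first one in $\MG$, if any, and select it.

Let $\ML$ consist of the selected terms and $\ML'$ of those never examined. Then $\ML$ covers the same bonds as $\MG$, and these include all bonds covered by $\ML'$. The families leading to $\ML$ are exactly those between $\ML$ and $\ML\cup\ML'$, which gives the formula.

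Let $j_1<j_2<\dotsb$ be the bonds at which a term is selected. If the $l$th selected term is neither the first nor the last, then it does not cover $j_{l+1}$, and by the order of examination it does not cover $j_{l-1}$. So we may take as classes the first term, the last term, and the others split by the parity of $l$.
\end{proof}

We begin with the low frequencies. Let
\[
W_n(s)=\E\Bigl(\prod_{i=1}^n\Gamma_i\sum_{\MG}\prod_{G\in\MG}G\Bigr),
\]
where $\MG$ runs over the families of terms with windows in $[1,n]\subset\Z$ that cover all its bonds. In particular, $W_1=\E\,\Gamma_1$. Define
\[
D_s(z)=1-\sum_{n\ge1}W_n(s)z^n,\qquad -\log D_s(z)=\sum_{n\ge1}Z_n^*(s)\frac{z^n}{n},\qquad z(s)=\e^{(1-s)h_0}.
\]

\begin{proposition}\label{prop:low}
Let $|\sigma-1|\le\delta$ and $|t|\le2\tau_1$.
\begin{enumerate}
\item[(a)] We have $Z_n^*(s)\ll_a\lambda^n$ for all $n$, and $Z_n(s)=Z_n^*(s)+O_a(\lambda^{-(1-3\eta)n})$ for allowed $n$.
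\item[(b)] There is a real number $P(\rho)=O(\eps^2+|c|)$ such that $Z_n(1)=\e^{nP(\rho)}+O_a(\lambda^{-n/2})$ for allowed $n$.
\item[(c)] If $P(\rho)=0$, then $D_s(z(s))/(s-1)$ has a holomorphic logarithm in this rectangle, which is $O_a(1)$ and is real for real $s$.
\end{enumerate}
\end{proposition}

\begin{proof}
Apply Lemma \ref{lem:lace} to $W_n$ with $n\ge2$. By H\"older's inequality and independence within each class, $\ML$ contributes at most $\|M_{[1,n]}\|_{p_0}\prod_{\ML}\|U_\iota\|_q$. The widths in $\ML$ add up to at least $n-1$, so \eqref{eq:M} and \eqref{eq:weights} give
\[
|W_n(s)|\le2\lambda^{\eta n/4-(1-\eta)(n-1)}\bigl(\exp(n\Lambda^{-\eta/2})-1\bigr).
\]
Consequently
\begin{equation}\label{eq:W}
\sum_{n\ge2}n|W_n(s)|\lambda^{(1-3\eta)n}\le\eps^2.
\end{equation}

Now expand the product in $Z_n^\flat(s)$. By the same argument, the families covering every bond of the cycle contribute $O(\lambda^{-(1-2\eta)n})$. Any other family cuts the cycle into arcs at its uncovered bonds, and the expectation factorizes over these arcs. These families therefore contribute the sum, over all ways of cutting the cycle into arcs, of the product of the corresponding $W_l$. This is the $n$th coefficient of $-zD_s'(z)/D_s(z)$, which is $Z_n^*(s)$. Moreover $|W_1|\le1+O(1/d)$, so $|D_s(z)|\gg_a1$ for $|z|\le1/\lambda$. Cauchy's estimate completes the proof of (a).

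We have $W_1(1)=1+O(\eps^2+|c|)$. By \eqref{eq:W} and Rouch\'e's theorem, $D_1$ has exactly one zero $z_0$ in $|z|\le\lambda^{1/2}$. It is real, and $z_0=1+O(\eps^2+|c|)$. The residue theorem gives (b) with $P(\rho)=-\log z_0$.

For (c), note that $|z(s)|\le\lambda^{1-5\eta}$. Hence
\[
D_s(z(s))=1-b(s)+O(\eps),\qquad b(s)=\sum_{\xi_0}\e^{-sf(g_0\xi_0)}=\frac1{g_0}\int_0^1\e^{-sf(u)}\dif u+O(\eps).
\]
Where $1\le f_0-h_0\le2$, both $|f'|$ and $\e^{-\sigma f}/g_0$ are of order $h^2$. So the image under $f$ of the measure $g_0^{-1}\e^{-\sigma f}\dif u$ has density $\gg1$ on an interval of length $1/2$. Its total mass is $1+O(h/d)$. It follows that $1-|b(s)|\gg d^{-2/3}$, and hence $\Re D_s(z(s))\gg d^{-2/3}$, when $|t|\ge d^{-1/3}$.

In the remaining rectangle, $1-b(s)=\bar f(s-1)+O(h^8|s-1|^2+\eps)$, where $\bar f=\E f_0(g_0\xi_0)\ge h_0$. The function $D_s(z(s))/(\bar f(s-1))$ is holomorphic there, because $D_1(1)=0$. It differs from $1$ by at most $1/2$ on the boundary, and hence also inside.
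\end{proof}

Since $P(\rho)=\lim n^{-1}\log Z_n(1)$, we have $|P(\rho)-P(\rho')|\le\|\rho-\rho'\|_\infty$ and $P(\rho+P(\rho))=0$.

We turn to the $m$th band. A \emph{block} is an interval of $N$ sites. Given a block in $\Z$, multiply the $\Gamma_i$ at its sites and the factors $1+G_{\iota,i}$ for which $w_\iota\le K$ and the window meets the block. Let $F(s)$ be the conditional expectation of this product given the letters outside the block.

\begin{proposition}\label{prop:high}
Let $t$ lie in the $m$th band, and suppose that $\E|F(s)|\le\e^{-mh^4}$. Then $Z_n(s)\ll_a\lambda^{-(1-3\eta)n}$ for all allowed $n\ge10K$.
\end{proposition}

\begin{proof}
In $Z_n^\flat(s)$ we expand only the factors of width greater than $K$, and apply Lemma \ref{lem:lace} for each $\mathcal B$. Fix $\ML$. In each gap between the windows of $\ML$, place as many blocks as possible with mutual distances greater than $K$. Blocks in different gaps are then also more than $K$ apart. If there are $b$ blocks in all, then
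\[
n\le\sum_{\ML}(w_\iota+N)+3Kb\le(1+\eta)\sum_{\ML}w_\iota+3Kb.
\]
The factors from $\ML\cup\ML'$ do not depend on the letters in the blocks, and no other factor involves two blocks. Integrating over the blocks therefore produces one translate of $F(s)$ for each of them.

Put $V=\min(1,|F(s)|)$, so that $\|V\|_q\le\e^{-mh^2}\le\lambda^{-3K}$. Then $|F(s)|$ is at most $V$ times the same conditional expectation with each factor $z$ replaced by $\max(1,|z|)$. Hence $\ML$ contributes at most
\[
\E\Bigl(M_{\Z/n\Z}\prod_{\ML}U_{\iota,i}\prod_{\text{blocks}}V\Bigr).
\]
The variables $V$ of non-adjacent blocks depend on disjoint sets of letters, so they split into three classes of independent variables. By H\"older's inequality, the contribution is at most
\[
2\lambda^{\eta n/4}\lambda^{-3Kb}\prod_{\ML}\|U_\iota\|_q\le2\lambda^{\eta n/4-(1-2\eta)n}\prod_{\ML}\lambda^{(1-\eta)w_\iota}\|U_\iota\|_q.
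\]
Summing over $\ML$ with \eqref{eq:weights} proves the result.
\end{proof}

The hypothesis on $F$ will be secured by choosing $J$ at random. For each $m\ge1$, let $H_m=\lceil\tau_m^{1/8}\rceil$. Take a smooth partition of unity $\{\psi_{m,j}\}_{j=1}^{H_m}$ on $\T$, with $\psi_{m,j}\ge0$ supported within $1/H_m$ of $j/H_m$ and $\|\psi_{m,j}\|_{C^2}\ll H_m^2$. Let the $\omega_{m,j}$ be independent, each being the mean of $d$ independent uniform variables on $[-1,1]$. Set
\[
J_m=\tau_m^{-1/2}\sum_j\omega_{m,j}\psi_{m,j},\qquad J=\sum_{m\ge1}J_m.
\]
Then $\|J_m\|_\infty\le\e^{-m}$ and $\sum_m\|J_m\|_{C^2}\le\eps^2$. We regard functions on $\T$ as functions of $x_0$, and put
\[
T_m=m\sqrt d,\qquad k_m=\lceil(1/2+2\eta)T_m/h\rceil.
\]
Call a random family of bumps \emph{adapted} if it has two properties. First, its members of depth less than $k_m$ are determined by $J_1,\dots,J_{m-1}$, for every $m$. Second, every finite subfamily gives an admissible roof for all choices in (A1). Write $\rho^{[k]}$ for the sum of $f_0+J$ and the members of depth at most $k$.

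\begin{proposition}\label{prop:random}
For an adapted family, the following event has positive probability. For all $m\ge1$, $k\ge k_m$, $|c|\le\eps$, and $|\sigma-1|\le\delta$, and all $t$ in the $m$th band, the roof $\rho^{[k]}+c$ satisfies
\[
\E|F(s)|\le\e^{-mh^4},\qquad |Z_n^\flat(s)|\le\e^{-mh^4}\quad\text{for }\max(3N,100k/\eta)\le n\le10K.
\]
\end{proposition}

\begin{proof}
Fix $m$, condition on all $J_{m'}$ with $m'\ne m$, and first take the roof $\rho^{[k_m-1]}$. Its bumps are now fixed. Let $\Phi(s)$ be either $F(s)$, or the conditional expectation of the integrand of $Z_n^\flat(s)$ given the letters outside a block, where $3N\le n\le10K$. We take $[1,N]$ as the block. The integrand involves factors at a set $I$ of at most $10K$ consecutive sites, and it has the form
\[
B(\xi,s)\exp\Bigl(-s\tau_m^{-1/2}\sum_j\omega_{m,j}\alpha_j(\xi)\Bigr).
\]
Here $B$ does not depend on $J_m$, $|B|\le M_I$, and $\sum_j|\alpha_j|\ll K^3\le\tau_m^{1/2}$. By \eqref{eq:M}, the words with $M_I>\e^{mh^7}$ contribute at most $\e^{-mh^5}$ to $\E\sup_s|\Phi(s)|$. Let $\Phi_0$ be the contribution of the other words.

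We write $\E|\Phi_0|^2$ as an expectation over two words $\xi,\xi'$ that agree outside the block and are independent inside it. Call the pair \emph{close} if each of $x_1(\xi),\dots,x_d(\xi)$ is within $2/H_m$ of some $x_i(\xi')$ with $i\in I$.

To estimate the probability of this, fix $\xi'$. For $1\le i\le d$, the coordinate $x_i(\xi)$ equals $\sum_{l=0}^{m-1}g_l\xi_{i+ld}$ up to a constant and an error $O(\Lambda^{-2m})$, which is present only on a cycle. These $d$ sums are independent. If one of them lies in a given interval of length $\Lambda^{-m}$ modulo $1$, then each of its letters has $O(1)$ possible values given the previous ones. So the pair is close with probability at most
\[
\Bigl(K\,O(h^2)^m\bigl(H_m^{-1}+\Lambda^{-m}\bigr)\Bigr)^d\le\Lambda^{-\eta md/50}.
\]

Next, we have
\[
\alpha_j(\xi)-\alpha_j(\xi')=\sum_{i\in I}\bigl(\psi_{m,j}(x_i(\xi))-\psi_{m,j}(x_i(\xi'))\bigr)+O(K^3H_m^2\lambda^{-K}).
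\]
On a cycle this is exact. For $F$, the pieces whose windows miss the block cancel in the difference, and the error accounts for the pieces of width greater than $K$. If the pair is not close, then some $\psi_{m,j}$ is at least $1/2$ at one $x_i(\xi)$ and vanishes at every $x_i(\xi')$, $i\in I$. For this $j$ we get $\alpha_j(\xi)-\alpha_j(\xi')\ge1/4$.

The mean of $\e^{-z\omega_{m,j}}$ has modulus at most $\e^{|\Re z|}\min(1,(d/|z|)^d)$. Hence, for $|\sigma-1|\le2\delta$ and $|t|\ge\tau_m/2$, the mean of $\E|\Phi_0(s)|^2$ over $J_m$ is
\[
\ll\e^{2mh^7}\Bigl(\Lambda^{-\eta md/50}+(8d\tau_m^{-1/2})^d\Bigr)\le\e^{-md}.
\]
As $\Phi_0$ is holomorphic, $|\Phi_0(s)|^2$ is at most its average over the disc of radius $\delta$ around $s$. Taking the supremum over the band thus costs a factor $O(\tau_{m+1}/\delta)=\e^{O(mh)}$, and the mean of $\E\sup_s|\Phi(s)|$ is at most $2\e^{-mh^5}$.

There are at most $10K$ choices of $\Phi$ for each $m$. By Markov's inequality, with positive probability $\E\sup_s|\Phi(s)|\le\e^{-2mh^4}$ for all $m$ and all choices.

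Passing from $\rho^{[k_m-1]}$ to $\rho^{[k]}$ changes the integrand only if a translate of some $\mathcal E_{k'}$, with $\max(k_m,k_0)\le k'\le k$, occurs at a site of $I$. By \eqref{eq:sparse} this has probability at most $\exp(-\eta m\sqrt d/3)$. By \eqref{eq:M} and H\"older's inequality, $\E|\Phi(s)|$ changes by at most $\e^{-2mh^4}$. Finally, adding $c$ multiplies $|\Phi(s)|$ by at most $\e^{20\eps K}\le\e^m$.
\end{proof}

We arrive at a prime orbit theorem that is uniform in the bumps.

\begin{proposition}\label{prop:count}
Suppose that the event of Proposition \ref{prop:random} occurs and that $T$ is large in terms of $a$. Let $k=\lfloor\eta^2T/(100h)\rfloor$ and $\rho=\rho^{[k]}+P(\rho^{[k]})$. For $0\le U\le T+2$, the number of orbits of $\rho$-length at most $U$ is
\[
\Li(\e^U)+O_a\bigl(T^2\e^{T-(1-7\eta)T/d}\bigr).
\]
\end{proposition}

\begin{proof}
All $n\ge n_1=\lceil\eta T/h\rceil$ are allowed. Put
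\[
\Pi(U)=\sum_{n\ge n_1}\frac1n\#\{x\in\Fix A^n:S_n\rho(x)\le U\}.
\]
Since $Z_n(1)\ll_a1$ and $\rho\ge\ell_*$, the Laplace--Stieltjes transform of $\Pi(U)-\Li(\e^U)$ converges for $\sigma>1$, where it equals
\[
H(s)=\sum_{n\ge n_1}Z_n(s)\frac{z(s)^n}{n}-\log\frac{s}{s-1}.
\]
Let $y=\e^{-\delta T}$. We claim that $H$ continues to $|\sigma-1|\le\delta$, $|t|\le y^{-2}$, and is $O_a(T\e^{2\eta T/d})$ there. Recall that $|z(s)|\le\lambda^{1-5\eta}$.

For $|t|\le2\tau_1$, Proposition \ref{prop:low}(a) shows that the series is $-\log D_s(z(s))$ plus a holomorphic function of size $O_a(\lambda^{2n_1})$. The claim then follows from part (c). For $\tau_1\le|t|\le y^{-2}$, the index of the band satisfies $md\le2\eta^2T/h+d$. Hence $3N\le n_1$ and $k_m\le k$. Propositions \ref{prop:high} and \ref{prop:random} and \eqref{eq:flat} then give $Z_n(s)\ll_a\lambda^{-(1-3\eta)n}$ for all $n\ge n_1$, which proves the claim. Since $\Pi$ and $\Li$ are non-decreasing, the same bound for $H$ holds on the whole line $\sigma=1+1/T$.

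Perron inversion along that line gives
\[
\frac1y\int_U^{U+y}\bigl(\Pi(u)-\Li(\e^u)\bigr)\dif u=\frac1{2\pi\I}\int H(s)\e^{sU}\frac{\e^{sy}-1}{ys^2}\dif s.
\]
We move the part $|t|\le y^{-2}$ to $\sigma=1-\delta$. The kernel is $O(\min(|s|^{-1},y^{-1}|s|^{-2}))$, so the integral is $O_a(T^2\e^{(1-\delta)T+2\eta T/d})$. By monotonicity, $\Pi(U)-\Li(\e^U)$ obeys the same bound. Finally, there are $O_a(\e^{2\eta T})$ orbits of period less than $n_1$, and repeated orbits contribute $O_a(\e^{2T/3})$ to $\Pi(U)$.
\end{proof}

\section{The main result}\label{sec:main}

We will fix the orbits of length up to about $T_m$ at the $m$th stage of an induction. Put
\[
\kappa_m=\frac{\eta^2T_m}{100h},\quad Q_m=\frac{(1+\eta^4)T_{m+2}}{h},\quad E_m=\e^{-(1-8\eta)T_m/d},\quad B_m=\e^{T_m-T_m/h^2}.
\]
An orbit is \emph{$m$-typical} if its period is at most $Q_m$ and its points have mutual distances greater than $\lambda^{-\eta\kappa_m}$. From now on $m$ is large in terms of $a$. The symbol $o$ refers to $m\to\infty$ with $a$ fixed, uniformly in the roof.

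\begin{lemma}\label{lem:typical}
\begin{enumerate}
\item[(a)] Let $\rho$ be admissible, and suppose that the centers of its trap, if it has one, have periods at most $Q_m$. Then the orbits of $\rho$-length at most $T_{m+2}$ that are not $m$-typical contain $o(B_m)$ points in total.
\item[(b)] Let $k\ge\kappa_{m-1}$. If $x$ lies on an $m$-typical orbit and $y\ne x$ has period at most $2k/(1+2\eta)$, then $|x-y|>2\lambda^{-k}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We have $\e^{-p\rho(x(\xi))}\le\nu(\xi_0)\e^{-(p-1)h_0+O(\eps)}\Theta(x(\xi))^p$. By (A3), the number of points in question with period greater than $Q_m$ is at most
\[
\e^{pT_{m+2}}\sum_{n>Q_m}2\e^{-((p-1)h_0-O(\eps))n}\ll_a\exp\Bigl(T_m-\frac{\eta^4T_m}{2h^{3/2}}\Bigr)=o(B_m).
\]
Put $u=\eta\kappa_m$. The points of period at most $3u$ are negligible. Let $x=x(\xi)$ have period $n\in(3u,Q_m]$, and suppose that $|A^ix-A^{i+j}x|\le\lambda^{-u}$ with $0<j<n$. As in Lemma \ref{lem:shadow}, we have $\xi_{l+j}=\xi_l+(\Delta z)_l$ for $l$ in an interval of $2u-O_a(1)$ sites, where $z$ takes values in $\{-1,0,1\}$. At least a third of these sites form a set disjoint from its translate by $j$. So there are $O_a(n^23^{2u}a^{n-2u/3})$ such points. Summing over $n$ gives $O_a(\exp(T_m+2\eta^4T_m-\eta^3T_m/200))=o(B_m)$.

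(b) Suppose that $|x-y|\le2\lambda^{-k}$, and let $n$ be the period of $y$. For $|i|\le n/2+1$ we have $|A^i(x-y)|\ll_a\lambda^{-1.9\eta k}$, so this distance is at most $\lambda^{-u}/2$. The points $A^{-\lfloor n/2\rfloor}x$ and $A^{\lceil n/2\rceil}x$ are then within $\lambda^{-u}$ of each other, and hence equal. So $x-y\in\Fix A^n$, and expansiveness gives $x=y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
We call the numbers $\ell_j$ \emph{targets}, counted with multiplicity, and write $\mathcal N(U)$ for the number of targets up to $U$. By \eqref{eq:PNT}, an interval of length $y\in[\e^{-m/2},1]$ at distance $O_a(1)$ from $T_m$ contains $\asymp_a y\e^{T_m}/T_m$ targets. This is of larger order than $B_m$. Fix a smooth function $0\le\chi\le1$, supported in the ball of radius $1/2$ in the tangent space of $X$, with $\chi(0)=1$. Put $\chi_{y,k}(x)=\chi(\lambda^k(x-y))$.

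Choose $m_0$ sufficiently large in terms of $a$. At each stage $m\ge m_0$ we create bumps of depth at least $k_m$, using only $J_1,\dots,J_m$, and we assign targets to some orbits. All centers of bumps will lie on assigned orbits. Choices are made according to fixed enumerations.

Let $\hat\rho_m$ be the sum of $f_0+J_1+\dots+J_m$, the earlier bumps of depth at most $\kappa_m$, and the constant $c_m$ for which $P(\hat\rho_m)=0$. Let $\rho_m^-$ be $\hat\rho_m$ plus the remaining earlier bumps. Let $\rho_m$ be $\rho_m^-$ plus the bumps created at stage $m$. Write $L_m(\gamma)$ for the $\hat\rho_m$-length of $\gamma$. We carry out stage $m$ provided that
\begin{equation}\label{eq:test}
\bigl|\#\{\gamma:L_m(\gamma)\le U\}-\mathcal N(U)\bigr|\le E_m\e^{T_m}/T_m^2\qquad\text{for all }U\le T_m+1.
\end{equation}
If \eqref{eq:test} fails, we stop and create no further bumps.

We claim that
\begin{equation}\label{eq:c}
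|c_m-c_{m-1}|\le2\e^{-m},\qquad\text{and hence}\qquad\|\rho_m^--\rho_{m-1}\|_\infty\le3\e^{-m}.
\end{equation}
Adding $J_m$ changes $P$ by at most $\e^{-m}$. To see the effect of the bumps with depths in $(\kappa_{m-1},\kappa_m]$, take $n=md$. By \eqref{eq:sparse} and \eqref{eq:M}, they change $Z_n(1)$ by at most $\exp(-\eta^3T_m/(200h^2))\le\lambda^{-n/2}$. By Proposition \ref{prop:low}(b), they change $P$ by $O_a(\e^{\eps n}\lambda^{-n/2})\le\e^{-m}$.

Call $\gamma$ \emph{$m$-isolated} if its period is at most $Q_m$ and it has a point $x_\gamma$ with the following property: no other point of $\gamma$, or of any orbit of $\rho_m^-$-length at most $T_{m+2}$, lies within $\lambda^{-k_m}$ of $x_\gamma$. By Lemma \ref{lem:typical}(b), the balls of radius $\lambda^{-k_m}$ around points of $m$-typical orbits are disjoint, and they contain no other points of period at most $Q_m$. By part (a), all but $o(B_m)$ orbits of $\rho_m^-$-length at most $T_{m+2}$ are therefore $m$-isolated.

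Let $\MO_m$ be the set of orbits assigned up to stage $m$. We will maintain four properties.
\begin{enumerate}
\item[(I1)] Each orbit in $\MO_m$ has $\rho_m$-length equal to its target, and no target is used twice. All targets up to $T_m$ are used. At most $B_m$ others are used, and these are at most $T_m+2$.
\item[(I2)] Every other orbit has $\rho_m$-length at least $T_m-E_m$. If this length is at most $T_m+1/2$, the orbit is $m$-isolated.
\item[(I3)] We have $L_m(\gamma)\le T_m+E_m$ for all but at most $B_m$ orbits $\gamma\in\MO_m$.
\item[(I4)] Orbits of $\rho_m$-length at most $T_{m+1}+3$ have $\rho_m^-$-length at most $T_{m+2}$.
\end{enumerate}

\emph{The first stage.} Let $m=m_0$, so that $\rho_m^-=\hat\rho_m$ has no bumps. Among the orbits of length at most $T_m+1$, take all those that are not $m$-isolated. Add the shortest $m$-isolated ones until there are $\mathcal N(T_m)$ orbits in all. This is $\MO_m$. By \eqref{eq:test}, the isolated orbits taken have length at most $T_m+E_m$, and those left have length at least $T_m-E_m$. List $\MO_m$ as $\gamma_1,\gamma_2,\dotsc$ by increasing length, assign $\ell_j$ to $\gamma_j$, and create the trap
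\[
\beta_*=\sum_j\sum_{y\in\gamma_j}\Bigl(\frac{\ell_j}{L_m(\gamma_j)}-1\Bigr)\rho_m^-(y)\,\chi_{y,R},
\]
where $R\ge k_m$ is sufficiently large in terms of $a$ and $m_0$.

We distinguish two kinds of orbits. If $L=L_m(\gamma_j)<3h/2$, then $\gamma_j$ is a fixed point with coordinates in $[1/4,3/4]$. If $L\ge3h/2$, consider the periodic words of length $\lfloor L/(1.01h)\rfloor$ in the $\gg a/h^2$ letters with $Y_0\le1$. They code at least $\e^{0.45L}$ orbits of length less than $L-2$, and all of these lie in $\MO_m$. Since $\ell_j\sim\log j$, we get $\ell_j\ge L/3$ in this case. In both cases, adding $\beta_*$ leaves the roof above $2\ell_*-O(\eps)$.

For large $R$, the function $\beta_*$ is a bump of depth $R$, and its support meets no other orbit of period at most $T_{m+2}/\ell_*$. Properties (I1)--(I4) follow.

It remains to verify (A3). Let $\varrho\le1/(4a)$ be less than a third of the least distance between two centers. If $\Theta(A^ix)\ne1$, then $x$ follows the orbit of a center within $\varrho$ at all times in $[i-R/2-1,i+R/2+1]$. Merging those intervals that overlap, we obtain disjoint intervals of at least $R$ sites. On each of them $x$ follows a single such orbit, and we apply Lemma \ref{lem:shadow}. A site at which $x$ is near the center $y$ contributes to the expectation in (A3) a factor of at most
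\[
\mu\exp\bigl(\eps-f_0(y_0)+p(1+2\delta)\beta_*^-(y)\bigr),
\]
where $\mu=1$ for orbits of the first kind and $\mu=4$ for the second. This factor is at most $\e^{-\ell_*}$. For the first kind, this holds because $\beta_*^-(y)\le\max(0,L-\ell_1)$ and $(p(1+2\delta)-1)L\ll h^{-1/2}$. For the second kind, it holds because $\beta_*^-(y)\le2\rho_m^-(y)/3$.

Let $C_*$ be the number of centers. Each interval is specified by its first site $i\in I$ with $\Theta(A^ix)\ne1$, a center, and its length. The expectation is therefore at most
\[
\Bigl(1+16^dC_*\sum_{l\ge R}\e^{-\ell_*l}\Bigr)^{|I|}\le\e^{\eps|I|}.
\]
On a cycle of length $n$, the intervals may also merge all the way around. By expansiveness, $x$ is then a center. These words contribute at most $16^dC_*\e^{-\ell_*n}$, which is at most $1$ for $n\ge R$. This proves (A3).

\emph{The later stages.} Let $m>m_0$. Lengths now refer to $\rho_m^-$ unless stated otherwise. A \emph{candidate} is an unassigned orbit of length at most $T_m+1$. It is \emph{movable} if it is $m$-isolated, or if it is $(m-1)$-isolated and has length at most $T_{m-1}+1$. By (I4) and \eqref{eq:c}, in both cases no other point of an orbit of length at most $T_m+2$ lies within $\lambda^{-k_m}$ of $x_\gamma$.

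There are $o(B_m)$ candidates that are not movable. By (I2), their lengths exceed $T_{m-1}+1/3$. Only $O(B_m)$ targets above $T_{m-1}$ are in use, so we can assign to each of these candidates its own unused target within $\e^{-m/2}$ of its length.

Let $t_1\le\dots\le t_l$ be the targets up to $T_m$ that are still unused. Let $y_1\le y_2\le\dotsb$ be the lengths of the movable candidates $\gamma_1,\gamma_2,\dotsc$. Lemma \ref{lem:typical}(b) has two consequences. First, an unassigned $m$-typical orbit has length $L_m(\gamma)$. Second, an $m$-typical orbit of period greater than $2\kappa_m$ has $|L_m(\gamma)-L_{m-1}(\gamma)|\le\e^{-m/2}$, by \eqref{eq:c}. So, by (I3) and Lemma \ref{lem:typical}(a), all but $B_{m-1}+o(B_m)$ orbits of $\MO_{m-1}$ satisfy $L_m(\gamma)\le T_{m-1}+2E_{m-1}$. Subtracting $\MO_{m-1}$ from the count \eqref{eq:test}, we find that
\[
\#\{i:y_i\le U\}=\mathcal N(U)-\mathcal N(T_{m-1})+o(E_m\e^{T_m}/T_m)
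\]
for $T_{m-1}+2E_{m-1}\le U\le T_m+1$. The $t_i$ exceed $T_{m-1}$ and satisfy the same formula for $T_{m-1}\le U\le T_m$. Also $y_1\ge T_{m-1}-2E_{m-1}$, by (I2). It follows that there are more than $l$ movable candidates, and that
\[
|t_i-y_i|\ll_aE_m\quad(i\le l),\qquad y_l\le T_m+E_m,\qquad y_{l+1}\ge T_m-E_m.
\]

We assign $t_i$ to $\gamma_i$ for $i\le l$, and create the two bumps
\[
\beta_m=\sum_{i\le l}(t_i-y_i)\chi_{x_{\gamma_i},k_m},\qquad\beta_m'=\sum_\gamma e_\gamma\,\chi_{x'_\gamma,k_m'},\qquad k_m'=3\Bigl\lceil\frac{T_m+2}{\ell_*}\Bigr\rceil.
\]
The second sum runs over $\MO_{m-1}$ and the candidates that are not movable. In it, $x'_\gamma$ is any point of $\gamma$, and $e_\gamma$ is the target of $\gamma$ minus its length, so that $|e_\gamma|\le\e^{-m/2}$.

In each sum the supports are disjoint. Apart from its center, each support contains no point of an orbit of length at most $T_m+2$. For $\beta_m'$ this follows from the separation of periodic points. Hence all assigned orbits get exactly their target lengths, and the remaining candidates keep theirs. Every other length changes by a factor $1+O_a(E_m)$. The remaining candidates are $m$-isolated, since they are longer than $T_{m-1}+1$. As $B_{m-1}\le B_m/2$, properties (I1)--(I4) hold again. Moreover,
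\begin{equation}\label{eq:norms}
\|\beta_m\|_{C^r}\ll_aE_m\lambda^{rk_m}\ll_a\exp\Bigl(\bigl(r(\tfrac12+2\eta)-1+8\eta\bigr)\frac{T_m}{d}\Bigr),\qquad\|\beta'_m\|_{C^2}\ll_a\e^{-m/4}.
\end{equation}

\emph{Conclusion.} The sup norms of the $\beta_m$ and $\beta_m'$ add up to at most $\eps^2$, because $m_0$ is large. The family of bumps we have created is thus adapted, whether or not the procedure stops. Fix an outcome in the event of Proposition \ref{prop:random}. The roof in Proposition \ref{prop:count} with $T=T_m$ differs from $\hat\rho_m$ by $O(\e^{-m})$. That proposition and \eqref{eq:PNT} therefore give \eqref{eq:test} at every stage, so the procedure never stops.

By \eqref{eq:eta}, \eqref{eq:c}, and \eqref{eq:norms}, the roofs $\rho_m$ converge in $C^r$ to some $\rho\ge\ell_*$. By (I2) every orbit is eventually assigned. By (I1) its $\rho$-length is its target, and every target is used exactly once.

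Let $\mathcal M=X\times[0,1]/\bigl((x,1)\sim(Ax,0)\bigr)$ be the mapping torus of $A$, with second coordinate $u$. Choose a smooth $\phi\ge0$ with compact support in $(0,1)$ and integral $1$, and put
\[
v(x,u)=\ell_*/2+\bigl(\rho(x)-\ell_*/2\bigr)\phi(u).
\]
The $C^r$ vector field $v^{-1}\partial_u$ has return map $A$ and return time $\rho$, so its closed orbits have the required periods. Its flow is a $C^1$ time change of an Anosov flow, and is therefore Anosov \cite[Proposition 17.4.5]{KH}. It preserves the volume $v\,\Omega^d\wedge\mathrm du$.

Finally, equip $\mathcal M\times\R$, with last coordinate $E$, with the symplectic form $\Omega+\mathrm du\wedge\mathrm dE$. By Whitney's extension theorem there is a $C^2$ function $\mathcal H$ with $\mathcal H=0$ and $\partial\mathcal H/\partial E=1/v$ on $\mathcal M\times\{0\}$. On a neighborhood of this hypersurface, it is the regular level $\mathcal H=0$, and the Hamiltonian vector field along it is $v^{-1}\partial_u$.
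\end{proof}

\begin{remark}
The restriction $r<2$ comes from \eqref{eq:norms}. Orbits of period $n$ are counted with relative error about $\lambda^{-n}$, while a typical one is isolated only at scale about $\lambda^{-n/2}$. We do not know whether Theorem \ref{th:main} holds with $r=2$, or in dimension three.
\end{remark}

\section{The Riemann zeta function and Anosov flows with highly regular closed orbits}\label{sec:appl}

\begin{proof}[Proof of Corollary \ref{cor:zeta}]
If $\zeta(s)\ne0$ for $\Re s>\theta$, then $\pi(x)=\Li(x)+O(x^\theta\log x)$ by \cite[Theorem 30]{Ingham}. So Theorem \ref{th:main} applies to the rational primes, and $\zeta_\varphi(s)$ is the Euler product of $\zeta(s)$.
\end{proof}

Theorem \ref{th:main} also turns any construction of generalized primes satisfying \eqref{eq:PNT} into a construction of Anosov flows. We give two unconditional examples.

\begin{corollary}\label{cor:regular}
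Let $1<r<2$.
\begin{enumerate}
\item[(a)] Let $F$ be non-decreasing and right-continuous on $[1,\infty)$, with $F(1)=0$ and $F(x)=\Li(x)+O(x^\theta)$ for some $\theta<1$. There is a volume preserving $C^r$ Anosov flow with $|\pi_\varphi(x)-F(x)|\le2$ for all $x\ge1$. In particular, the error term in the prime orbit theorem can be bounded.
\item[(b)] There is a volume preserving $C^r$ Anosov flow for which $(s-1)\zeta_\varphi(s)$ extends to a holomorphic function without zeros on $\Re s>0$.
\end{enumerate}
\end{corollary}

\begin{proof}
By a theorem of Broucke and Vindas \cite[Theorem 1.2]{BV}, there are generalized primes whose counting function differs from $F$ by at most $2$. Theorem \ref{th:main} then gives (a).

For (b), take the system of \cite[Theorem 3.1]{BV}, for which
\[
\sum_{p_j^n\le x}\frac1n=\Li(x)+O(\log\log x).
\]
It satisfies \eqref{eq:PNT} with $\theta=1/2$. For the corresponding flow, $\log\zeta_\varphi(s)-\log(s/(s-1))$ is the Mellin--Stieltjes transform of the error term above, and is hence holomorphic for $\Re s>0$.
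\end{proof}

\end{document}
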